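\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\Gb}{\breve G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathscr C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dom}{\dot\omega}
\newcommand{\wW}{\widetilde W}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\FT}{\mathrm{FT}}
\DeclareMathOperator{\Hom}{Hom}
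\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[Almost characters of $p$-adic groups]{Almost characters of $p$-adic groups and affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lusztig conjectured that, on compact elements, the unipotent characters of a $p$-adic group span the same space as certain almost characters, which are traces of Frobenius built from the homology of affine Springer fibers. We prove this conjecture in the form where coinvariants are taken in the derived sense. The result holds for all depth-zero representations of every connected reductive group over every nonarchimedean local field. By passing to Jacquet modules, we obtain a cohomological expression for depth-zero characters at all regular semisimple elements. We also compute the parahoric restrictions of the almost characters and relate them to the nonabelian Fourier transform.
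\end{abstract}

\keywords{almost characters, character sheaves, affine Springer fibers, unipotent representations}
\subjclass[2010]{22E50, 20C33}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The class functions on a finite group of Lie type have two natural bases. One consists of the irreducible characters and the other of the characteristic functions of character sheaves \cite{LuCS}. Lusztig's nonabelian Fourier transform describes the passage between them. The second basis is the one that makes character values accessible, because its values are traces of Frobenius on cohomology groups. For $p$-adic groups, a lift of the Fourier transform appears in the work of M\oe glin and Waldspurger on $\mathrm{SO}_{2n+1}$ \cite{MW}. Aubert, Ciubotaru and Romano have proposed such a lift for all split groups, acting on the restrictions of unipotent characters to compact elements \cite{ACR1,ACR2}. Behind these constructions lies the question of what should replace character sheaves for a $p$-adic group.

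Lusztig proposed an answer for split adjoint groups over $\mathbb F_q((t))$ in \cite{LuA1,LuA2}. He let an affine Weyl group act on the homology of an affine Springer fiber with coefficients in a cuspidal character sheaf, and he defined unipotent almost characters as traces of Frobenius on multiplicity spaces for this action. He conjectured that these spaces are finite dimensional, and that the almost characters span the same space of functions on compact regular semisimple elements as the unipotent characters. Bezrukavnikov and Varshavsky \cite{BV} worked with derived coinvariants instead. They proved an analogue of the conjecture for the supercuspidal $L$-packets attached to depth-zero characters in general position of unramified tori, in equal characteristic.

In this paper, we prove the derived form of the conjecture, and we extend it from unipotent representations to all representations of depth zero. The group need not be split, quasi-split or tamely ramified. The field may have characteristic zero, and there is no condition on the residual characteristic.

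\subsection{}
To state the results, let $\bG$ be a connected reductive group over a nonarchimedean local field $F$. Let $\breve F$ be the completed maximal unramified extension of $F$, with Frobenius $\sigma$. Put $G=\bG(F)$ and $\Gb=\bG(\breve F)$. Let $\Gb^0\subset\Gb$ be the subgroup generated by the parahoric subgroups, and let $\Omega=\Gb/\Gb^0$. We fix $\omega\in\Omega^\sigma$ and write $G_c^\omega$ for the set of elements of $G$ that have image $\omega$ and are compact modulo the center.

Let $P_J\subset\Gb$ be a standard parahoric subgroup normalized by a representative $\dom$ of $\omega$, and let $U_J$ be its pro-unipotent radical. Then $D_J=P_J\dom/U_J$ is a connected component of a reductive group. For $\gamma\in G_c^\omega$ we have the affine Springer fiber
\begin{equation}\label{e:asf}
X_{J,\gamma}=\{gP_J\in\Gb^0/P_J\mid g^{-1}\gamma g\in P_J\dom\}.
\end{equation}
A cuspidal character sheaf $A$ on $D_J$ pulls back to $X_{J,\gamma}$. The homology $H_i(X_{J,\gamma},A)$, which is often infinite dimensional, is a module over a twisted group algebra of a relative affine Weyl group. In Section \ref{s:pairs} we assemble these algebras into a linear category $\sC^0$, so that the homology groups form a single right $\sC^0$-module $\cH_i(\gamma)$.

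\begin{thm}[Theorem \ref{t:finite}]\label{t:intro-finite}
If $\gamma$ is regular semisimple, then $\bigoplus_iH_i(X_{J,\gamma},A)$ is finitely generated over this twisted group algebra.
\end{thm}

A \emph{Weil module} $V$ is, roughly, a finite-dimensional projective representation of the extended relative Weyl group, together with a compatible action of $\sigma$ (see Definition \ref{d:weil}). By Theorem \ref{t:intro-finite}, we may define the \emph{almost character} of $V$ on regular semisimple elements of $G_c^\omega$ by
\begin{equation}\label{e:chi}
\chi_V(\gamma)=\sum_{i,j}(-1)^{i+j}\tr\bigl(\sigma,\Tor_j^{\sC^0}(\cH_i(\gamma),V)\bigr).
\end{equation}
The module $V$ also determines a sum of character sheaves $K_J(V)$ on each $D_J$.

\begin{thm}[Theorem \ref{t:main}]\label{t:intro-main}
As functions on the regular semisimple elements of $G_c^\omega$, the almost characters $\chi_V$ and the Harish-Chandra characters of the irreducible depth-zero representations of $G$ span the same space. The same holds for the unipotent almost characters and the unipotent representations.

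More precisely, $\chi_V$ is the character of a virtual representation whose parahoric restrictions are the characteristic functions of the sheaves $K_J(V)$.
\end{thm}

Applying the theorem to Levi subgroups, we express depth-zero characters in terms of almost characters at all regular semisimple elements, compact or not (Corollary \ref{c:all}).

\subsection{}
The last assertion of Theorem \ref{t:intro-main} ties the almost characters to the Fourier transform. We spell this out in the Iwahori-spherical case. There a tempered representation $\pi$ has a specialization $\pi_{q\to1}$, which is a representation of the extended affine Weyl group.

\begin{cor}[Corollary \ref{c:FT}]
Let $\bG$ be split, let $\omega=1$, and let $\pi$ be an irreducible tempered Iwahori-spherical representation. Then $\chi_{\pi_{q\to1}}$ is the character of a virtual unipotent representation whose restriction to each parahoric subgroup is the nonabelian Fourier transform of the restriction of $\pi$.
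\end{cor}

\begin{rem}
Two things are not proved here. First, the definition in \cite{LuA1} uses underived multiplicity spaces for a particular class of modules. Theorem \ref{t:intro-finite} shows that such spaces are finite dimensional, but Theorem \ref{t:intro-main} concerns the derived definition (\ref{e:chi}). The higher $\Tor$ groups do contribute to it (Example \ref{ex:SL2}). Second, we identify $\chi_V$ by its parahoric restrictions, and we do not expand it in terms of Langlands parameters. That expansion is the subject of \cite{LuA2} and \cite[Conjecture 1.3]{ACR2}.
\end{rem}

The main difficulty is that $X_{J,\gamma}$ is usually not of finite type, so the Lefschetz formula does not apply to it. We write the derived coinvariants as a homotopy colimit over parahoric subgroups and show that all but finitely many Schubert cells contribute nothing. The trace of Frobenius on what remains is an alternating sum over a finite part of the building. The same sums compute characters, by the work of Schneider--Stuhler and Meyer--Solleveld \cite{SS,MS}.

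\begin{rem}
The cancellation of distant Schubert cells is adapted from the stabilization theorem of Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV}. For rank-one coefficients on the full affine flag variety in equal characteristic, finite generation goes back to \cite{BKV,BV}. The idea of gluing character sheaves over an alcove is due to Li and Nadler; see \cite{Li,LNY}. A geometric description of the unipotent cocenter by Bezrukavnikov, Ciubotaru, Kazhdan and Varshavsky is announced in \cite[Remark 1.2]{ACR2}. We have not seen that work, and it may overlap with the split unipotent case of our results.
\end{rem}

\subsection{Structure of the paper}
Section \ref{s:prelim} collects what we need about buildings, parahoric restriction and character sheaves. In Section \ref{s:pairs} we define cuspidal pairs and Weil modules, and we show that they account for all compatible systems of class functions on the reductive quotients. Section \ref{s:homology} contains the cancellation argument and the proof of Theorem \ref{t:intro-finite}. We prove Theorem \ref{t:intro-main} in Section \ref{s:formula}. Section \ref{s:examples} treats Iwahori-spherical representations.

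\subsection{Notation and conventions}
We write $\mathbb F_q$ and $k$ for the residue fields of $F$ and $\breve F$, and $\varpi$ for a uniformizer of $F$. Varieties over $k$ are considered up to perfection, which does not affect \'etale cohomology. We fix a prime $\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\CC$. For a complex $K$ with an isomorphism $\sigma^*K\to K$, we write $\chi_K$ for its characteristic function.

A virtual representation is a finite $\CC$-linear combination of irreducible smooth representations. We write $\Theta_\pi$ both for the distribution character of $\pi$ and for the locally constant function representing it on the regular semisimple set. A superscript $\sigma$, $g$, etc.\ on a set denotes fixed points.

\section{Preliminaries}\label{s:prelim}

\subsection{Parahoric subgroups}
Our reference for Bruhat--Tits theory is \cite{KP}. Let $\breve\cB$ be the reduced building of $\Gb$, so that $\cB=\breve\cB^\sigma$ is the reduced building of $G$. An element of $G$ is compact modulo the center if and only if it fixes a point of $\cB$. The set $G_c^\omega$ is open and closed in $G$.

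For a point or facet $x$ of $\breve\cB$, let $P_x\subset\Gb$ be the parahoric subgroup and $U_x$ its pro-unipotent radical. For $m\ge1$, let $P_x(m)$ be the kernel of reduction modulo $\varpi^m$ on the parahoric group scheme. We call the groups $U_x$ and $P_x(m)$ \emph{small}. They are inverse limits of connected unipotent groups over $k$.

Fix a maximal $\breve F$-split torus $\mathbf S$, defined over $F$, whose apartment $\cA$ contains a $\sigma$-stable alcove $\fa$. Let $N$ be the normalizer of $\mathbf S$ in $\Gb$, and let $I=P_\fa$. The Iwahori--Weyl group is $\wW=N/(N\cap I)=W\rtimes\Omega$, where $W$ is the affine Weyl group. The group $\Omega$ is abelian, and $\bar\fa$ is a strict fundamental domain for $W$. The image of $G$ in $\Omega$ is $\Omega^\sigma$, and each $\eta\in\Omega^\sigma$ has a representative $\dot\eta\in N\cap G$. We write $U_a$ for the subgroup attached to an affine root $a$, and $\Delta$ for the set of simple affine roots.

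Let $\cJ$ be the set of $\omega$-stable subsets $J\subset\Delta$ for which $W_J$ is finite. Each $J\in\cJ$ determines a facet $\fa_J$ of $\bar\fa$, groups $P_J$, $U_J$ and $L_J=P_J/U_J$, and the variety $D_J=P_J\dom/U_J$. Dividing $P_J\langle\dom\rangle/U_J$ by a discrete central subgroup exhibits $D_J$ as a connected component of a reductive group with identity component $L_J$. The sets $\fa_J^\omega$ are the open faces of the polytope $\bar\fa^\omega$, and we put $d(J)=\dim\fa_J^\omega$. If $J\subset J'$, then $U_{J'}\subset U_J\subset P_J\subset P_{J'}$. As a variety, $U_J/U_{J'}$ is the product of the images of the groups $U_b$, where $b$ runs over the positive roots of $L_{J'}$ that are not roots of $L_J$.

The set $\cF_J=\Gb^0/P_J$ of facets of type $J$ is an ind-projective variety over $k$ \cite{PR,Zhu,BS}. For $x\in\breve\cB$, let $Y_0(x)\subset\cF_\emptyset$ be the set of chambers whose closure contains $x$. For $m\ge1$, let $Y_m(x)$ be the set of chambers fixed by $P_x(m)$. These are projective subvarieties, they are stable under the stabilizer of $x$, and they exhaust $\cF_\emptyset$. A facet fixed by $P_x(m)$ is a face of a chamber in $Y_m(x)$, namely of the projection to that facet of any chamber in $Y_0(x)$.

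\subsection{Parahoric restriction}

\begin{defn}
A \emph{compatible system} is a family $f=(f_J)_{J\in\cJ^\sigma}$, where $f_J$ is an $L_J^\sigma$-invariant function on $D_J^\sigma$, such that:
\begin{enumerate}
\item for $J\subset J'$ and $y\in(P_J\dom)^\sigma$, the value $f_J(y)$ is the average of $f_{J'}$ over $yU_J^\sigma$;
\item for $\eta\in\Omega^\sigma$, conjugation by $\dot\eta$ carries $f_J$ to $f_{\eta J}$.
\end{enumerate}
\end{defn}

A virtual representation $\pi$ gives the compatible system $f(\pi)$ defined by $f_J(\pi)(y)=\tr(y,\pi^{U_J^\sigma})$. We call $f(\pi)$ the parahoric restriction of $\pi$.

For a connected reductive group $L$ over $\mathbb F_q$, let $e\in\CC[L^\sigma]$ be the sum of the central idempotents of the unipotent characters. We call $f$ \emph{unipotent} if $e*f_J=f_J$ for all $J$. If $\pi$ is irreducible and unipotent, then $f(\pi)$ is unipotent. If $\pi$ is irreducible and not unipotent, then $e*f_J(\pi)=0$ for all $J$ \cite{LuI,MP}.

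Let $\tau$ be a $\sigma$-stable facet, and let $g\in G_c^\omega$ stabilize $\tau$. By Lang's theorem, $\tau=h\fa_J$ with $h\in G\cap\Gb^0$ and $J\in\cJ^\sigma$. We put $f_\tau(g)=f_J(h^{-1}gh)$. The family $(f_\tau)$ is $G$-equivariant. For a $\sigma$-stable projective subvariety $Y\subset\cF_\emptyset$, define
\begin{equation}\label{e:theta}
\theta_Y^f(g)=\sum_\tau(-1)^{\dim\tau^{\sigma,g}}f_\tau(g),\qquad g\in G_c^\omega.
\end{equation}
Here $\tau$ runs over the faces of chambers in $Y$ that are stable under both $\sigma$ and $g$.

\begin{lem}\label{l:MS}
Let $\pi$ be a virtual depth-zero representation and let $x\in\cB$. If $\varphi\in C_c^\infty(G_c^\omega)$ is supported in the stabilizer of $x$, then
\[
\Theta_\pi(\varphi)=\int\varphi(g)\,\theta^{f(\pi)}_{Y_m(x)}(g)\,dg\qquad\text{for all large }m.
\]
In particular, $f(\pi)$ determines the restriction of $\Theta_\pi$ to $G_c^\omega$.
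\end{lem}

\begin{proof}
We may assume that $\pi$ is irreducible. The points of $\cB$ fixed by $P_x(m)$ form a finite convex union $\Sigma_m$ of closed chambers. By \cite[Theorem 2.4]{MS}, the cellular chain complex of $\Sigma_m$ with coefficients $\tau\mapsto\pi^{U_\tau^\sigma}$ is a resolution of $E_m=\sum_{\tau\subset\Sigma_m}\pi^{U_\tau^\sigma}$. An automorphism of finite order of a $d$-dimensional polytope, with fixed set of dimension $d'$, acts on the orientation by $(-1)^{d-d'}$. So $\theta^{f(\pi)}_{Y_m(x)}$ agrees with the character of $E_m$ on the support of $\varphi$. Since $\pi$ has depth zero, the spaces $E_m$ exhaust it. Hence $E_m$ contains the image of $\pi(\varphi)$ for large $m$.
\end{proof}

We will also use the density theorem: if $\varphi\in C_c^\infty(G)$ has trace zero in every irreducible representation, then every invariant distribution vanishes on $\varphi$. See \cite{Kaz}, and \cite{HL,CH} for fields of arbitrary characteristic.

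\subsection{Character sheaves}\label{s:CS}
Let $D$ be a connected component of a reductive group over $k$ with identity component $L$. Let $\CS(D)$ be the semisimple category of finite direct sums of character sheaves on $D$, in the sense of \cite[\S28]{LuD}. We regard its objects as perverse sheaves on the conjugation stack $[D/L]$. Thus the constant sheaf sits in degree $0$.

Let $Q=L_1U_Q$ be a parabolic subgroup of $L$. If the set $D_1$ of elements of $D$ normalizing $Q$ and $L_1$ is nonempty, then it is a coset of $L_1$, and we call it a \emph{Levi piece} of $D$. The correspondence
\[
[D/L]\xleftarrow{\ \mathsf p\ }[D_1U_Q/Q]\xrightarrow{\ \mathsf r\ }[D_1/L_1]
\]
defines $\res=\mathsf r_!\mathsf p^*$ and its right adjoint $\ind=\mathsf p_*\mathsf r^*$. A character sheaf is \emph{cuspidal} if all its proper restrictions vanish. We use the following results, which hold in every characteristic.

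\begin{enumerate}
\item[(C1)] The functors $\res$ and $\ind$ are transitive and preserve the categories $\CS$. They also preserve the subcategories generated by the unipotent, and by the non-unipotent, character sheaves \cite[\S\S27--32]{LuD}.
\item[(C2)] Every character sheaf is a summand of $\ind A$ for some cuspidal $A$. The complex $\ind A$ is the intermediate extension of a local system obtained from $A$ by direct image along a finite Galois covering of a stratum. This description does not involve $Q$ and is compatible with transitivity. For cuspidal $A_1,A_2$ on Levi pieces $D_1,D_2$, it gives
\[
\Hom(\ind A_1,\ind A_2)=\bigoplus_{nL_1}\Hom({}^nA_1,A_2),
\]
where $n\in L$ satisfies $nD_1n^{-1}=D_2$ \cite[\S\S3, 5--7, 27, 30]{LuD}.
\item[(C3)] If $D$ is defined over $\mathbb F_q$, the characteristic functions of the $\sigma$-stable character sheaves are linearly independent \cite[\S\S21, 30]{LuD}.
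\item[(C4)] The Deligne--Lusztig character $R_T(\theta)$ of $L^\sigma$ is the characteristic function of the complex induced from the Kummer local system of $\theta$, with its natural Frobenius structure \cite{LuG}, \cite[II, Theorem 5.5]{Sh}.
\end{enumerate}
Since $\mathsf r^*=\mathsf r^!$ is fully faithful, the adjunction map $\mathsf p^*K\to\mathsf r^*\res K$ becomes an isomorphism after applying $\mathsf r_!$. In other words,
\begin{equation}\label{e:unit}
R\Gamma_c(yU_Q,K)\xrightarrow{\ \sim\ }R\Gamma_c(yU_Q,\mathsf r^*\res K)\qquad\text{for all }y\in D_1.
\end{equation}

\begin{lem}\label{l:basis}
The characteristic functions of the $\sigma$-stable character sheaves form a basis of the $L^\sigma$-invariant functions $f$ on $D^\sigma$. Those of the unipotent character sheaves span the subspace defined by $e*f=f$.
\end{lem}

\begin{proof}
Fix a Borel subgroup $B\subset L$ and a Kummer local system $\mathcal L$ on its torus quotient. Say that a complex $C$ on $L$ or on $D$ has \emph{type} $\mathcal L$ if it is equivariant for conjugation by $B$ and $\mathcal L$-equivariant for left translation by $B$. Let $\Av C$ be its direct image from the conjugation quotient by $B$ to the conjugation quotient by $L$. On each $B$-double coset, the cohomology sheaves of $C$ are sums of the rank-one local systems used to define character sheaves. So all perverse constituents of $\Av C$ are character sheaves in the series of $\mathcal L$. Conversely, by the decomposition theorem, each character sheaf in this series is a summand of some $\Av C$.

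Let $K'$ be any complex on $[D/L]$, and let $C$ be a complex of type $\mathcal L$ on $L$. Then $(\Av C)*K'=\Av(C*K')$, and $C*K'$ has type $\mathcal L$. Hence, if $K$ is a character sheaf on $L$ in the series of $\mathcal L$, all constituents of $K*K'$ are character sheaves on $D$ in that series.

Let $\cI(D)$ and $\cI'(D)$ be the spans of the characteristic functions of the unipotent and the non-unipotent character sheaves. The functions $\chi_{K'}$ span all invariant functions on $D^\sigma$, as one sees by taking local systems on single orbits. Therefore
\[
\cI(L)*f\subset\cI(D),\qquad \cI'(L)*f\subset\cI'(D)
\]
for every invariant $f$. In particular, $\cI(L)$ and $\cI'(L)$ are ideals in the center of $\CC[L^\sigma]$. Each irreducible character lies in the ideal generated by any $R_T(\theta)$ in which it occurs. So (C4) gives $e\in\cI(L)$ and $1-e\in\cI'(L)$. The lemma now follows from (C3) and the identity $f=e*f+(1-e)*f$.
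\end{proof}

\section{Cuspidal pairs and Weil modules}\label{s:pairs}

\subsection{Definitions}\label{s:defs}
A \emph{Levi coset} is a subset $c\subset\wW$ that is $\wW$-conjugate to $W_J\omega$ for some $J\in\cJ$. Put $W_c=cc^{-1}$, and let $E_c\subset\cA$ be the affine subspace of points fixed by all elements of $c$. Suppose that $y\in E_c$ and that $w\in W$ satisfies $w^{-1}y\in\fa_J$. Since $\bar\fa$ is a strict fundamental domain, $w^{-1}y$ is fixed by $\omega$, and $w^{-1}cw\subset W_J\omega$. This gives a cell decomposition
\begin{equation}\label{e:cells}
E_c=\bigsqcup_{J\in\cJ}\ \bigsqcup_{\substack{w\in W/W_J\\ w^{-1}cw\subset W_J\omega}}w\,\fa_J^\omega.
\end{equation}

Let $M_c\subset\Gb$ be the centralizer of the cocharacters of $\mathbf S$ fixed by $W_c$. The group $P_c=M_c\cap P_y$ is a parahoric subgroup of $M_c$, and it does not depend on $y\in E_c$. Let $\dot c\in N$ represent an element of $c$. We write $L_c$ and $D_c$ for the quotients of $P_c$ and $P_c\dot c$ by the pro-unipotent radical of $P_c$. If $c=W_J\omega$, then $D_c=D_J$. If $c\subset W_J\omega$, then $D_c$ is a Levi piece of $D_J$, and every Levi piece is conjugate to one of these. An element $n\in N$ induces an isomorphism $D_c\to D_{ncn^{-1}}$.

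A \emph{cuspidal pair} $\xi=(c,A)$ consists of a Levi coset $c$ and a cuspidal character sheaf $A$ on $D_c$. The cuspidal pairs are the objects of a linear category $\sC$ with
\[
\Hom_\sC\bigl((c,A),(c',A')\bigr)=\bigoplus_{w\in\wW/W_c,\ wcw^{-1}=c'}\Hom({}^{\dot w}A,A').
\]
Each summand has dimension at most one. It is independent of the representative $\dot w\in N$ because $A$ is $L_c$-equivariant. We call a nonzero element of a single summand an \emph{elementary morphism} lying over $w$. Let $\sC^0\subset\sC$ be the subcategory obtained by allowing only $w\in W$. Let $\sC_J\subset\sC^0$ be obtained by allowing only $c\subset W_J\omega$ and $w\in W_J$. The Frobenius acts on $\sC$ by $\sigma(c,A)=(\sigma(c),\sigma_*A)$.

Let $\cW_\xi$ be the group of elementary automorphisms of $\xi=(c,A)$ in $\sC$. It is a central extension by $\CC^\times$ of the stabilizer of $A$ in $N_{\wW}(c)/W_c$. If $\lambda\in X_*(\mathbf S)$ is fixed by $c$, then $\lambda(\varpi)$ acts trivially on $D_c$. Together with the identity map of $A$, it therefore defines an element of $\cW_\xi$. These elements form a lattice $\Lambda_\xi$. The lattices $\Lambda_\xi$ are respected by $\sigma$ and by elementary morphisms; in particular, $\Lambda_\xi$ is normal in $\cW_\xi$. Moreover, $\Lambda_\xi$ maps injectively to a subgroup of finite index in $N_{\wW}(c)/W_c$. This has two consequences:
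\begin{enumerate}
\item[(F1)] the algebra $\End_{\sC^0}(\xi)$ is Noetherian;
\item[(F2)] an isomorphism class in $\sC$ meets only finitely many isomorphism classes in each $\sC_J$, and hence in $\sC^0$.
\end{enumerate}

A (left) \emph{module} over one of these categories is a linear functor to vector spaces, and a right module is a contravariant one. A module is \emph{finite} if its values are finite dimensional and vanish outside finitely many isomorphism classes. Every $\sC_J$-module is a direct sum of finite simple modules.

\begin{defn}\label{d:weil}
A \emph{Weil module} is a finite $\sC$-module $V$ together with an isomorphism $\phi\colon V\to V\circ\sigma$. It is \emph{unipotent} if $V(c,A)=0$ whenever $A$ is not unipotent. Weil modules over $\sC_J$, for $J\in\cJ^\sigma$, are defined in the same way.
\end{defn}

\begin{lem}\label{l:KJ}
For $\xi=(c,A)$ in $\sC_J$, write $\ind_J\xi$ for the complex on $D_J$ induced from $A$. The rule
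\[
\Hom(K_J(V),\ind_J\xi)=V(\xi)
\]
defines an anti-equivalence $V\mapsto K_J(V)$ from finite $\sC_J$-modules to $\CS(D_J)$. For $J\subset J'$ there are natural, transitive isomorphisms $\res K_{J'}(V)\cong K_J(V|_{\sC_J})$.
\end{lem}

\begin{proof}
By the conjugacy of maximal tori, the cosets in (C2) have representatives in $W_J$. So $\ind_J$ is a fully faithful functor $\sC_J\to\CS(D_J)$, and every simple object is a summand of an object in its image. This proves the first claim. For $\xi$ in $\sC_J$, adjunction and transitivity give
\[
\Hom(\res K_{J'}(V),\ind_J\xi)=\Hom(K_{J'}(V),\ind_{J'}\xi)=V(\xi),
\]
naturally in $\xi$. This proves the second.
\end{proof}

We write $K_J(V)$ for $K_J(V|_{\sC_J})$ when $V$ is a finite module over a larger category.

\begin{lem}\label{l:glue}
\begin{enumerate}
\item Let $H_J$, $J\in\cJ$, be right $\sC_J$-modules with transitive isomorphisms $H_{J'}|_{\sC_J}\cong H_J$. Then they are the restrictions of a canonical right $\sC^0$-module.
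\item Let $H$ be a right $\sC^0$-module and $V$ a left one. Then $\Tor^{\sC^0}_*(H,V)$ is the homology of the cellular complex of $\bar\fa^\omega$ with terms $\bigoplus_{d(J)=j}H\otimes_{\sC_J}V$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi=(c,A)$. To the cell $w\fa_J^\omega$ in (\ref{e:cells}), attach the space $H_J({}^{\dot w^{-1}}\xi)$. It is independent of the representative $\dot w$ of $wW_J$ up to canonical isomorphism. The given isomorphisms make these spaces into a local system on $E_c$, which is constant because $E_c$ is an affine space. Let $H(\xi)$ be its space of sections. This construction is functorial in $\xi$, which proves (1).

For (2), the modules $\sC^0\otimes_{\sC_J}V$ are projective, since $\sC_J$ is semisimple. The value of $\sC^0\otimes_{\sC_J}V$ at $\xi$ is a sum of copies of $V(\xi)$ indexed by the cells of type $J$ in (\ref{e:cells}). So the cellular complex with terms $\bigoplus_{d(J)=j}\sC^0\otimes_{\sC_J}V$, evaluated at $\xi$, is the chain complex of $E_c$ with coefficients in $V(\xi)$. It is therefore a projective resolution of $V$.
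\end{proof}

\subsection{Relating Weil modules and compatible systems}
Let $V$ be a Weil module. Then $\phi$ induces isomorphisms $\sigma^*K_{\sigma J}(V)\to K_J(V)$. For $J\in\cJ^\sigma$, put $f_J(V)=\chi_{K_J(V)}$. The family $f(V)$ is a compatible system. Indeed, condition (1) follows from Lemma \ref{l:KJ} and (\ref{e:unit}). Condition (2) holds because conjugation by $\dot\eta$ is $\sigma$-equivariantly isomorphic to the identity functor of $\sC$. If $V$ is unipotent, then so is $f(V)$, by (C1) and Lemma \ref{l:basis}.

\begin{prop}\label{p:span}
Every compatible system $f$ is a linear combination of systems $f(V)$. If $f$ is unipotent, the modules $V$ can be taken to be unipotent.
\end{prop}

\begin{proof}
A \emph{twisted pair} $(\xi,\psi)$ consists of a cuspidal pair $\xi$ and an elementary morphism $\psi\colon\sigma\xi\to\xi$. An elementary morphism $\rho\colon\xi\to\xi'$ conjugates it to $(\xi',\rho\psi\sigma(\rho)^{-1})$. By a \emph{class function} on twisted pairs we mean a function that is invariant under conjugation and homogeneous of degree one in $\psi$. A Weil module $V$ gives the class function $\mathsf t_V(\xi,\psi)=\tr(V(\psi)\circ\phi,V(\xi))$.

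We first translate each $f_J$ into such a function. Choose a Weil structure on each $\sigma$-stable simple $\sC_J$-module $V$. The resulting functions $\mathsf t_V$ are linearly independent. By Lemma \ref{l:basis}, the functions $\chi_{K_J(V)}$ form a basis of the invariant functions on $D_J^\sigma$. For any Weil module $V'$ over $\sC_J$, the functions $\mathsf t_{V'}$ and $\chi_{K_J(V')}$ have the same coefficients in these two families, namely the traces of $\phi$ on the multiplicity spaces. So there is an injective linear map $\beta_J$ with $\beta_J(\chi_{K_J(V')})=\mathsf t_{V'}$ for all $V'$. Put $\mathsf t_J=\beta_J(f_J)$. By Lemma \ref{l:KJ} and the compatibility of $f$, the function $\mathsf t_J$ is the restriction of $\mathsf t_{J'}$ whenever $J\subset J'$, and the family $(\mathsf t_J)$ is invariant under $\Omega^\sigma$.

Next we glue the $\mathsf t_J$. Let $(\xi,\psi)$ be a twisted pair, with $\xi=(c,A)$ and $\psi$ lying over $w$. Then $w\sigma$ acts on $E_c$. Call the pair \emph{compact} if $w\in W$ and $w\sigma$ has a fixed point $y\in E_c$. In that case, choose $w_1\in W$ with $w_1y\in\bar\fa$. The point $w_1y$ is fixed by an element of $W\sigma$, hence by $\sigma$. So it lies in $\fa_J$ for some $J\in\cJ^\sigma$, and conjugation by $\dot w_1$ carries $(\xi,\psi)$ to a twisted pair of $\sC_J$. Let $\mathsf t(\xi,\psi)$ be the value of $\mathsf t_J$ on that pair.

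This value does not depend on $w_1$, because $\mathsf t_J$ is a class function. It is locally constant in $y$, because the $\mathsf t_J$ are compatible with restriction. The fixed set of $w\sigma$ in $E_c$ is connected, so the value does not depend on $y$. If two compact pairs are conjugate by a morphism lying over $W\eta$, then $\eta\in\Omega^\sigma$. Hence $\mathsf t$ is a class function on compact pairs for conjugation in $\sC$, and it extends every $\mathsf t_J$. Since the $\beta_J$ are injective, it remains to write $\mathsf t$ as a linear combination of the restrictions of functions $\mathsf t_V$.

The function $\mathsf t$ is supported on finitely many isomorphism classes of objects $\xi$, and these are unipotent if $f$ is. We treat one class at a time. Fix a twisted pair $(\xi,\psi_0)$. It defines an automorphism $\vartheta\colon\rho\mapsto\psi_0\sigma(\rho)\psi_0^{-1}$ of $\cW_\xi$, which preserves $\Lambda=\Lambda_\xi$. Twisted pairs with first entry $\xi$ correspond to elements of the coset $\cW_\xi\vartheta$ in $\cW_\xi\rtimes\langle\vartheta\rangle$. Weil modules supported on the class of $\xi$ correspond to finite-dimensional representations of this group on which $\CC^\times$ acts by scalar multiplication.

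By (F2), finitely many elements $g_1,\dots,g_r\in\cW_\xi\vartheta$ represent all the compact pairs up to conjugation and scalars. The $\cW_\xi$-conjugacy class of $g_i$ is a finite union of cosets of subgroups of $\Lambda$. Every subgroup $\Lambda'\subset\Lambda$ is the intersection of the groups $\Lambda'+m\Lambda$. Moreover, $zg_j$ is conjugate to $g_i$ modulo $\Lambda$ for only finitely many $z\in\CC^\times$. So for a suitable $m\ge1$, an element $zg_j$ is conjugate to $g_i$ modulo $m\Lambda$ only if it is conjugate to $g_i$.

It follows that $\mathsf t$ extends to a class function on $(\cW_\xi/m\Lambda)\vartheta$. Such a function is a $\vartheta$-twisted trace on a twisted group algebra of a finite group. It is thus a linear combination of twisted characters of $\vartheta$-stable simple modules. These modules give the required $V$.
\end{proof}

\section{The homology of affine Springer fibers}\label{s:homology}

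\subsection{The affine Springer action}
Let $\gamma\in\Gb^0\dom$. The ind-variety $X_{J,\gamma}$ of (\ref{e:asf}) is the set of facets of type $J$ stabilized by $\gamma$. It maps to $[D_J/L_J]$ by $g\mapsto g^{-1}\gamma g$. For $K\in\CS(D_J)$, put
\[
H_i(X_{J,\gamma},K)=\varinjlim H^i(X',K)^*,
\]
where $X'$ runs over the projective subvarieties of $X_{J,\gamma}$. For $J\subset J'$, proper base change gives $H_i(X_{J',\gamma},\ind K)=H_i(X_{J,\gamma},K)$. By Lemma \ref{l:glue}(1), the right $\sC_J$-modules $\xi\mapsto H_i(X_{J,\gamma},\ind_J\xi)$ therefore glue to a right $\sC^0$-module $\cH_i(\gamma)$. This is Lusztig's construction of the affine Springer action \cite{LuW,LuA1}. We have
\begin{equation}\label{e:coinv}
\cH_i(\gamma)(W_J\omega,A)=H_i(X_{J,\gamma},A),\qquad \cH_i(\gamma)\otimes_{\sC_J}V=H_i(X_{J,\gamma},K_J(V))
\end{equation}
for finite $V$. The second identity is clear for representable $V$, and it follows in general by semisimplicity. If $\gamma\in G$, the transpose of the geometric Frobenius maps $\cH_i(\gamma)(\xi)$ to $\cH_i(\gamma)(\sigma\xi)$. Together with $\phi$, it defines the action of $\sigma$ in (\ref{e:chi}).

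\subsection{Truncation}
We need a version of these groups in which $\gamma$ varies in a coset. Let $U$ be either a small subgroup or the trivial group. Let $Y\subset\cF_\emptyset$ be a projective subvariety, with image $Y_J$ in $\cF_J$. Put
\[
Z_J=\{(gP_J,u)\in Y_J\times U\mid g^{-1}\gamma ug\in P_J\dom\},\qquad M_J(V)=R\Gamma_c(Z_J,K_J(V))^*.
\]
All the sheaves and maps involved descend to a connected unipotent quotient of $U$ by a congruence subgroup. We compute $R\Gamma_c$ on such a quotient and twist it by $[2\nu](\nu)$, where $\nu$ is the dimension of the quotient. The result is independent of this choice.

For $J\subset J'$, the map $Z_J\to Z_{J'}$ is proper. By adjunction, Lemma \ref{l:KJ} gives a morphism $K_{J'}(V)\to K_J(V)$ between the pullbacks of these sheaves to $[P_J\dom/P_J]$. It induces a map $M_J(V)\to M_{J'}(V)$.

These maps are homotopy coherent. To see this, we work with derived $\infty$-categories \cite{LZ}, defining that of $[P_J\dom/P_J]$ as the colimit over its finite-dimensional quotients. Let $V_1$ and $V_2$ be finite modules over $\sC_J$ and $\sC_{J'}$. The complex of morphisms from $K_{J'}(V_2)$ to $K_J(V_1)$ on this stack is $R\Hom(K_{J'}(V_2),\ind K_J(V_1))$. It has no cohomology in negative degrees, because both arguments are perverse. So the mapping space is discrete, equal to $\Hom_{\sC_J}(V_1,V_2)$, and there are no higher coherence data to choose. Thus $(J,V)\mapsto M_J(V)$ is a functor to the derived $\infty$-category of vector spaces. We extend it from finite modules to all modules by filtered colimits.

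For any $\sC^0$-module $V$, define
\[
M_Y(\gamma U,V)=\hocolim_{J\in\cJ}M_J(V),\qquad M(\gamma U,V)=\varinjlim_YM_Y(\gamma U,V).
\]
The poset opposite to $\cJ$ is the face poset of $\bar\fa^\omega$. Filtering by $d(J)$ therefore gives a spectral sequence
\begin{equation}\label{e:ss1}
E^1_{j,i}=\bigoplus_{d(J)=j}H_i(M_J(V))\ \Longrightarrow\ H_{i+j}(M_Y(\gamma U,V)),
\end{equation}
whose first differential is the cellular one. Take $U=1$ and pass to the limit over $Y$. By (\ref{e:coinv}) and Lemma \ref{l:glue}(2), we obtain
\begin{equation}\label{e:ss2}
E^2_{j,i}=\Tor_j^{\sC^0}(\cH_i(\gamma),V)\ \Longrightarrow\ H_{i+j}(M(\gamma,V)).
\end{equation}

\subsection{Cancellation of Schubert cells}
Fix $x\in\bar\fa^\omega$ and a real number $r\ge0$. Write $W=\prod W_\iota$ according to the irreducible components $\Delta_\iota$ of $\Delta$. We say that $w=(w_\iota)$ is \emph{distant} if $(wa)(x)>r$ for some $a\in\Delta_\iota$ with $w_\iota\ne1$. A positive linear combination of the roots in $\Delta_\iota$ is a positive constant. So the inequalities $a\le r$, $a\in\Delta_\iota$, define a bounded region in the corresponding factor of $\cA$, and this region is empty when $r=0$. Hence all but finitely many $w$ are distant, and when $r=0$ every $w\ne1$ is distant.

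\begin{lem}\label{l:cancel}
Let $\gamma\in I\dom$. Let $U\subset I$ be a small subgroup that contains all $I$-conjugates of the groups $U_a$ with $a(x)>r$. Let $Y'$ and $Y=Y'\sqcup IwI/I$ be $I$-stable projective subvarieties of $\cF_\emptyset$, with $w$ distant. Then $M_{Y'}(\gamma U,V)\to M_Y(\gamma U,V)$ is an isomorphism for every $V$.
\end{lem}

\begin{proof}
Put $J_w=\{a\in\Delta\mid wa>0\}$. If $J\not\subset J_w$, then $w$ is not minimal in $wW_J$, and $Y_J=Y'_J$. If $J\subset J_w$, then $Y_J\setminus Y'_J=IwP_J/P_J$, and $IwI/I$ maps isomorphically onto this cell. An element of $I\dom$ carries the cell of $w$ to the cell of $\omega w\omega^{-1}$. So there is nothing to prove unless $w$ commutes with $\omega$, which we now assume. For every $J\subset J_w$ in $\cJ$, the part of $Z_J$ lying over the new cell is then identified with
\[
Z^w=\{(gI,u)\in IwI/I\times U\mid g^{-1}\gamma ug\in I\dom\}.
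\]
The cone of our map is the homotopy colimit of the diagram equal to $R\Gamma_c(Z^w,K_J(V))^*$ for $J\subset J_w$ and to $0$ otherwise.

Choose $a\in\Delta_\iota$ as in the definition of a distant element, and let $O\subset\Delta_\iota$ be its $\omega$-orbit. Since $\omega$ fixes $w$ and $x$, we have $(wa')(x)>r$ for all $a'\in O$. In particular, $O\subset J_w$. Since $w_\iota\ne1$, the set $J_w$ does not contain $\Delta_\iota$. So the members of $\cJ$ contained in $J_w$ fall into pairs $J\subset J'=J\sqcup O$. We claim that for each such pair the map
\begin{equation}\label{e:pair}
R\Gamma_c(Z^w,K_{J'}(V))\longrightarrow R\Gamma_c(Z^w,K_J(V))
\end{equation}
is an isomorphism. Granting this, the $E^1$-page of (\ref{e:ss1}) for the cone is the mapping cone of an isomorphism, and the lemma follows.

The claim involves only $V|_{\sC_{J'}}$, so we may assume that this module is finite. It suffices to check the claim on the fiber of $Z^w$ over a point $gI$, where $g=i\dot w$ with $i\in I$. The map $u\mapsto g^{-1}\gamma ug$ identifies this fiber with a subset of $I\dom$ that is stable under right translation by
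\[
H=g^{-1}Ug\cap U_J.
\]
Passing to the fibers of the quotient by $H$, we reduce to a single coset $yH$.

Let $b$ be a positive root of $L_{J'}$ that is not a root of $L_J$. Then $b$ is a sum of roots in $J'\subset J_w$, at least one of which lies in $O$. Hence $(wb)(x)>r$. It follows that $gU_bg^{-1}=iU_{wb}i^{-1}\subset U$, that is, $U_b\subset H$. Taking the product over all such $b$, we see that $H\to U_J/U_{J'}$ is surjective and has a section as a map of varieties. Thus $yH$ is isomorphic to $(yU_J/U_{J'})\times(H\cap U_{J'})$, and the morphism $K_{J'}(V)\to K_J(V)$ is pulled back from the first factor. The claim now follows from (\ref{e:unit}) and the K\"unneth formula.
\end{proof}

To treat $U=1$, we show that the family $X_{J,\gamma u}$ is trivial near a regular semisimple element.

\begin{lem}\label{l:rs}
Let $\gamma\in G_c^\omega$ be regular semisimple, and let $x\in\cB$. There exist $U=P_x(m)$ and a $\sigma$-equivariant morphism $h\colon U\to U_x$ with the following property. For every $u\in U$, the elements $\gamma$ and $h(u)^{-1}\gamma u\,h(u)$ stabilize the same facets $\tau$ of $\breve\cB$, and they are congruent modulo $U_\tau$ for each such $\tau$.
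\end{lem}

\begin{proof}
Let $\mathbf T$ be the connected centralizer of $\gamma$. Embed $\bG$ in a general linear group, and let $\mathsf e_\mu$ be the projectors onto the weight spaces of $\mathbf T$ over a splitting field. The map
\[
\mathbf T\backslash\bG\times\mathbf T^{\mathrm{reg}}\to\bG^{\mathrm{rs}},\qquad(g,\delta)\mapsto g^{-1}\delta g,
\]
is finite. So the entries of $g^{-1}\mathsf e_\mu g$ are integral over the coordinate ring of $\bG^{\mathrm{rs}}$. They are therefore bounded by a constant whenever $\delta\in\mathbf T(\breve F)$ is near $\gamma$ and $g^{-1}\delta g$ lies in the bounded set $\bigcup_JP_J\dom$. For such $g$, the element
\[
g^{-1}tg=1+\sum_\mu(\mu(t)-1)\,g^{-1}\mathsf e_\mu g
\]
tends to $1$ uniformly as $t\to1$ in $\mathbf T(\breve F)$. Hence there is an open subgroup $T'\subset\mathbf T(\breve F)$ such that $T'\subset U_\tau$ for every facet $\tau$ stabilized by some element of $\gamma T'$. All elements of $\gamma T'$ then stabilize the same facets $\tau$, and they are congruent modulo $U_\tau$.

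The map $\bG\times\mathbf T\to\bG$, $(h,t)\mapsto\gamma^{-1}h\gamma th^{-1}$, is smooth at $(1,1)$. So it has an $F$-analytic section $u\mapsto(h(u),t(u))$ near $1$, taking $1$ to $(1,1)$. For large $m$, this section is defined on $P_x(m)$ and takes values in $U_x\times T'$. In the natural coordinates on $P_x(m)$, it is given by integral power series whose coefficients tend to zero. Modulo each power of $\varpi$ these series are polynomials, so $h$ is a morphism of pro-algebraic varieties over $k$. Finally, $h(u)^{-1}\gamma u\,h(u)=\gamma t(u)\in\gamma T'$.
\end{proof}

\begin{prop}\label{p:stable}
Let $\gamma\in G_c^\omega$ fix $x\in\cB$. Assume either that $U\subset U_x$ is small, or that $U=1$ and $\gamma$ is regular semisimple. Then for all large $m$, the map
\[
M_{Y_m(x)}(\gamma U,V)\longrightarrow M(\gamma U,V)
\]
is an isomorphism for every $\sC^0$-module $V$. If $U=U_x$, this also holds for $m=0$.
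\end{prop}

\begin{proof}
By \cite[Theorem 7.2]{St}, $\gamma$ normalizes a Borel subgroup of $P_x/U_x$, and so it stabilizes a chamber in $Y_0(x)$. The assertion does not involve $\sigma$. After conjugating by $\Gb^0$, we may thus assume that $\gamma\in I\dom$ and $x\in\bar\fa^\omega$. The varieties $Y_m(x)$ are then $I$-stable.

If $U$ is small, it contains a congruence subgroup of $I$. So Lemma \ref{l:cancel} applies for some $r$, and it applies with $r=0$ if $U=U_x$. Choose $m$ such that $Y_m(x)$ contains the cells of all non-distant $w$. Adding the remaining cells one at a time, in order of increasing length, gives the result.

Now let $U=1$. Take the small subgroup $U'$ and the map $h$ provided by Lemma \ref{l:rs}, conjugated along with $\gamma$. Since $h$ takes values in $I$, the map $(gI,u)\mapsto(h(u)^{-1}gI,u)$ identifies the variety $Z^w$ for $\gamma U'$ with the product of $U'$ and the variety $Z^w$ for $\gamma$. By the congruences in Lemma \ref{l:rs}, this identification respects the sheaves $K_J(V)$ and the maps between them. So the map (\ref{e:pair}) for $\gamma$ is the same as the one for $\gamma U'$. It is therefore an isomorphism for distant $w$, and we conclude as before.
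\end{proof}

\begin{thm}\label{t:finite}
Let $\gamma\in G_c^\omega$ be regular semisimple. For every cuspidal pair $\xi$, the module $\bigoplus_i\cH_i(\gamma)(\xi)$ is finitely generated over $\End_{\sC^0}(\xi)$. For every finite module $V$, the space $\bigoplus_{i,j}\Tor_j^{\sC^0}(\cH_i(\gamma),V)$ is finite dimensional.
\end{thm}

\begin{proof}
Put $\mathcal E=\End_{\sC^0}(\xi)$. It acts on the right on the projective module $V_\xi=\Hom_{\sC^0}(\xi,-)$. By (\ref{e:ss2}) and Proposition \ref{p:stable}, we have isomorphisms of $\mathcal E$-modules
\[
\cH_i(\gamma)(\xi)\cong H_i(M(\gamma,V_\xi))\cong H_i(M_Y(\gamma,V_\xi))
\]
for a suitable $Y$.

The terms of (\ref{e:ss1}) for this $Y$ have the form $H\otimes_{\sC_J}V_\xi$, where $H(\xi')=H^i(Z_J,\ind_J\xi')^*$ is finite dimensional. By (F2), only finitely many isomorphism classes of objects $\xi'$ contribute. So these terms are finitely generated over $\mathcal E$, and almost all of them vanish. The first claim now follows from (F1). The second follows from the first, together with (F1) and Lemma \ref{l:glue}(2).
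\end{proof}

\section{The character formula}\label{s:formula}

Throughout this section, $V$ is a Weil module and $f=f(V)$.

\subsection{The distribution attached to a Weil module}

\begin{lem}\label{l:trace}
Let $\gamma\in G_c^\omega$ fix $x\in\cB$. Let $Y$ be $\sigma$-stable, and let $U\subset U_x$ be $\sigma$-stable and either small or trivial. Then
\[
\tr\bigl(\sigma,M_Y(\gamma U,V)\bigr)=\int_{U^\sigma}\theta_Y^f(\gamma u)\,du,
\]
where $du$ has total mass one.
\end{lem}

\begin{proof}
In (\ref{e:ss1}), only the terms with $J\in\cJ^\sigma$ contribute to the trace. Taking into account the action of $\sigma$ on the orientation of $\fa_J^\omega$, the term for $J$ appears with the sign $(-1)^{\dim\fa_J^{\sigma,\omega}}$. By the Grothendieck--Lefschetz formula, $\tr(\sigma,M_J(V))$ is the average over $u\in U^\sigma$ of $\sum_\tau f_\tau(\gamma u)$, where $\tau$ runs over the facets in $Y_J^\sigma$ stabilized by $\gamma u$. Summing over $J$ gives (\ref{e:theta}).
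\end{proof}

\begin{prop}\label{p:dist}
There is a $G$-invariant distribution $\Theta_V$ on $G_c^\omega$ with the following properties.
\begin{enumerate}
\item If $\varphi$ is supported in the stabilizer of $x\in\cB$, then $\Theta_V(\varphi)=\int\varphi\,\theta^f_{Y_m(x)}$ for all large $m$.
\item If $J\in\cJ^\sigma$ and $\varphi$ is a function on $(P_J\dom)^\sigma$ inflated from $D_J^\sigma$, then $\Theta_V(\varphi)=\int\varphi f_J$.
\item On the regular semisimple set, $\Theta_V$ is represented by the function $\chi_V$, which is locally constant.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\gamma\in G_c^\omega$ fix $x$, and let $U\subset U_x$ be small and $\sigma$-stable. By Lemma \ref{l:trace} and Proposition \ref{p:stable}, the average of $\theta^f_{Y_m(x)}$ over $\gamma U^\sigma$ equals $\tr(\sigma,M(\gamma U,V))$ for all large $m$. So (1) defines a distribution on the intersection of $G_c^\omega$ with the stabilizer of $x$. The complex $M(\gamma U,V)$ does not depend on $x$, so these distributions agree on overlaps and glue to a distribution $\Theta_V$. It is $G$-invariant because $(f_\tau)$ is $G$-equivariant and $gY_m(x)=Y_m(gx)$.

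For (2), let $x$ be the barycenter of $\fa_J$ and let $\gamma\in(P_J\dom)^\sigma$. By the last assertion of Proposition \ref{p:stable}, we must show that the average of $\theta^f_{Y_0(x)}$ over $\gamma U_x^\sigma$ is $f_J(\gamma)$. In the rest of this paragraph, all facets are stable under $\sigma$ and $\gamma$. If $\tau$ is a face of a chamber in $Y_0(x)$, let $\tau\vee x$ be the smallest facet whose closure contains $\tau$ and $x$. The group $U_x$ fixes $\tau$, and $U_x^\sigma U_\tau^\sigma=U_{\tau\vee x}^\sigma$ \cite[\S I.2]{SS}. By compatibility, the average in question is
\[
\sum_{\tau'}n(\tau')f_{\tau'}(\gamma),\qquad n(\tau')=\sum_{\tau\vee x=\tau'}(-1)^{\dim\tau^{\sigma,\gamma}},
\]
where $\tau'$ runs over the facets whose closure contains $x$. For each such $\tau'$, the sum of $n(\tau'')$ over the faces $\tau''$ of $\tau'$ is the Euler characteristic of the compact convex set $(\overline{\tau'})^{\sigma,\gamma}$, which is $1$. By induction, $n(\fa_J)=1$ and all other $n(\tau')$ vanish. This proves (2).

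For (3), let $\gamma$ be regular semisimple and fix $x$. Take $U$ and $h$ as in Lemma \ref{l:rs}. For $u\in U^\sigma$, the element $h(u)\in U_x^\sigma$ preserves $Y_m(x)$. Hence $\theta^f_{Y_m(x)}$ is constant on $\gamma U^\sigma$, for every $m$. So on this neighborhood $\Theta_V$ is the constant
\[
\lim_m\theta^f_{Y_m(x)}(\gamma)=\tr(\sigma,M(\gamma,V)),
\]
where we used Lemma \ref{l:trace} and Proposition \ref{p:stable} for the trivial subgroup. By Theorem \ref{t:finite}, the $E^2$-page of (\ref{e:ss2}) is finite dimensional. The last trace is therefore $\chi_V(\gamma)$.
\end{proof}

\subsection{Almost characters and characters}

\begin{thm}\label{t:main}
Let $\bG$ be a connected reductive group over a nonarchimedean local field, and let $\omega\in\Omega^\sigma$.
\begin{enumerate}
\item For every Weil module $V$, there is a virtual depth-zero representation $\Pi(V)$ of $G$ such that $f_J(\Pi(V))=\chi_{K_J(V)}$ for all $J\in\cJ^\sigma$. Any such $\Pi(V)$ satisfies $\Theta_{\Pi(V)}=\Theta_V$ on $G_c^\omega$. In particular,
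\[
\Theta_{\Pi(V)}(\gamma)=\chi_V(\gamma)\qquad\text{for all regular semisimple }\gamma\in G_c^\omega.
\]
\item For every irreducible depth-zero representation $\pi$, there are finitely many Weil modules $V_i$ and numbers $z_i\in\CC$ such that
\[
\Theta_\pi(\gamma)=\sum_iz_i\,\chi_{V_i}(\gamma)\qquad\text{for all regular semisimple }\gamma\in G_c^\omega.
\]
\item If $V$ is unipotent, then $\Pi(V)$ can be chosen unipotent. If $\pi$ is unipotent, then the $V_i$ can be chosen unipotent.
\end{enumerate}
\end{thm}

\begin{proof}
Extend $\Theta_V$ by zero to an invariant distribution on $G$. Let $\mathcal T\subset C_c^\infty(G)$ be the finite-dimensional space spanned by the functions inflated from the sets $D_J^\sigma$, $J\in\cJ^\sigma$. By the density theorem, $\Theta_V$ vanishes on every element of $\mathcal T$ on which all irreducible characters vanish. Hence $\Theta_V$ agrees on $\mathcal T$ with the character of a virtual representation $\Pi(V)$. Irreducible representations of positive depth have trace zero on $\mathcal T$, so we may discard them. Proposition \ref{p:dist}(2) now gives $f(\Pi(V))=f(V)$.

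For any virtual depth-zero representation with this parahoric restriction, Lemma \ref{l:MS} and Proposition \ref{p:dist}(1) give $\Theta_{\Pi(V)}=\Theta_V$ on $G_c^\omega$. Together with Proposition \ref{p:dist}(3), this proves (1).

For (2), use Proposition \ref{p:span} to write $f(\pi)=\sum_iz_if(V_i)$. Then $\pi$ and $\sum_iz_i\Pi(V_i)$ have the same parahoric restriction. By Lemma \ref{l:MS}, their characters agree on $G_c^\omega$.

Finally, discarding the non-unipotent constituents of $\Pi(V)$ replaces $f_J(V)$ by $e*f_J(V)$. This changes nothing when $V$ is unipotent. The second half of (3) follows from the second half of Proposition \ref{p:span}.
\end{proof}

For a regular semisimple $\gamma\in G$, let $M_\gamma$ be the Levi subgroup whose roots are those $\alpha$ with $|\alpha(\gamma)|=1$. Let $N_\gamma$ be the unipotent subgroup contracted by $\gamma$. The element $\gamma$ is compact modulo the center of $M_\gamma$.

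\begin{cor}\label{c:all}
Let $\pi$ be an irreducible depth-zero representation of $G$. Fix a parabolic subgroup with Levi decomposition $MN'$, and a coset in $M$ of the subgroup generated by the parahoric subgroups of $M$. On the set of regular semisimple $\gamma$ in this coset with $(M_\gamma,N_\gamma)=(M,N')$, the function $\Theta_\pi$ is a finite linear combination of almost characters of $M$.
\end{cor}

\begin{proof}
By Casselman's theorem \cite{Cas}, $\Theta_\pi(\gamma)$ is the value at $\gamma$ of the character of the unnormalized Jacquet module $\pi_{N'}$. This module has finite length, and its constituents have depth zero \cite{MP}. Now apply Theorem \ref{t:main}(2) to $M$.
\end{proof}

\begin{rem}
A Weil module for $\sigma$ is also one for $\sigma^n$, and the groups $\Tor_j^{\sC^0}(\cH_i(\gamma),V)$ do not depend on $n$. So one module $V$ gives a virtual representation of $\bG(F_n)$ for every unramified extension $F_n/F$. The character values of all these representations at $\gamma$ are the traces of the powers of a single operator on a finite-dimensional graded space.
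\end{rem}

\section{Examples in the Iwahori-spherical case}\label{s:examples}

We end with the simplest cuspidal pair. Let $\bG$ be split, let $\omega=1$, and let $\xi_0=(\{1\},\CC)$ be the constant sheaf on the torus $L_\emptyset$. Then $\End_\sC(\xi_0)=\CC[\wW]$, and $\sigma$ acts trivially on this algebra. So every finite-dimensional representation $V$ of $\wW$ gives a unipotent Weil module, with $\phi$ the identity. Its almost character is
\[
\chi_V(\gamma)=\sum_{i,j}(-1)^{i+j}\tr\Bigl(\sigma,\Tor_j^{\CC[W]}\bigl(H_i(X_{\emptyset,\gamma},\CC),V\bigr)\Bigr).
\]

For an irreducible representation $E$ of $W_J$, let $\rho_E$ be the corresponding unipotent character in the principal series of $L_J^\sigma$, and put
\[
R_E=\frac1{|W_J|}\sum_{w\in W_J}\tr(w,E)\,R_{T_w}(1).
\]
We view the nonabelian Fourier transform $\FT_J$ as the linear map taking each unipotent character to the almost character with the same label. Thus $\FT_J(\rho_E)=R_E$.

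Let $\pi$ be an irreducible tempered representation with Iwahori-fixed vectors. Its specialization $\pi_{q\to1}$ is a representation of $\wW$, and we have $f_J(\pi)=\sum_E[\pi_{q\to1}:E]\,\rho_E$; see \cite[\S2.4]{ACR2}.

\begin{cor}\label{c:FT}
For all $J$, we have $f_J(\Pi(\pi_{q\to1}))=\FT_J(f_J(\pi))$. If all simple factors of $\bG$ have type $A$, then $\Theta_\pi(\gamma)=\chi_{\pi_{q\to1}}(\gamma)$ for every regular semisimple $\gamma$ lying in a parahoric subgroup of $G$.
\end{cor}

\begin{proof}
By (C4), the characteristic function of $K_J(V)$ is $\sum_E[V:E]\,R_E$. So the first claim follows from Theorem \ref{t:main}(1). In type $A$ we have $R_E=\rho_E$, and the second claim follows from Lemma \ref{l:MS}.
\end{proof}

\begin{ex}\label{ex:SL2}
Let $\bG=\mathrm{SL}_2$, so that $W$ is the infinite dihedral group. Let $\pi$ be the Steinberg representation, so that $\pi_{q\to1}=\mathrm{sgn}$. Take $\gamma=\left(\begin{smallmatrix}1&1\\ \varpi&1+\varpi\end{smallmatrix}\right)$. Its images in the reductive quotients at both vertices of $\fa$ are regular unipotent. So $X_{\emptyset,\gamma}$ is a point, and $W$ acts trivially on its homology. The ordinary coinvariants $H_0(W,\mathrm{sgn})$ vanish, while $H_1(W,\mathrm{sgn})$ is one dimensional. Hence $\chi_{\mathrm{sgn}}(\gamma)=-1$. This is the value of the Steinberg character on elliptic elements, and here it comes entirely from $\Tor_1$.
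\end{ex}

\end{document}
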